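# Merging along ridges and the shapes of projectively unique polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define a variant of the merging operation of Novik and Zheng in which two 4-polytopes are joined across a ridge. The joint has no free parameters, and it forces a prescribed cross-ratio in every realization. We use it to prove that for $d\ge4$, every $d$-polytope $Q$ with algebraic coordinates is a subpolytope of a projectively unique $d$-polytope that is arbitrarily close to $Q$ and shares a chosen facet with $Q$. Consequently, for $k\ge3$ every algebraic $k$-polytope is a facet of a projectively unique $(k+1)$-polytope, and for $d\ge4$ the projectively unique $d$-polytopes are dense among convex bodies. Both statements are sharp in the dimension.

## 1 Introduction

The subject of this paper is the range of shapes that projectively unique polytopes can have.

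A polytope $P$ is *projectively unique* if every combinatorial isomorphism from $P$ to another polytope is induced by a projective transformation. A polytope is *algebraic* if its vertices have real algebraic coordinates. Every combinatorial type has an algebraic realization. Hence a projectively unique polytope, and each of its faces, is projectively equivalent to an algebraic polytope.

In low dimensions combinatorics says little about shape. A projectively unique 3-polytope has at most nine edges [Gr, Section 4.8], and the shape of any one facet of a 3-polytope can be chosen freely [BG]. The latter fails in dimension four [Kl, RG]. Below [Be] and Dobbins [Do] proved that every algebraic $k$-polytope $G$ has a *stamp* of dimension $k+2$. This is a polytope with a face that is projectively equivalent to $G$ in every realization.

A stamp controls one face, and controlling the whole polytope is harder. After the classical constructions of [PS, Mc], Adiprasito and Ziegler [AZ] found infinite families of projectively unique polytopes in dimensions $d\ge69$. Adiprasito and Padrol [AP] then showed that every algebraic polytope $G$ is a face of a projectively unique polytope. They use Lawrence extensions, so the dimension they need grows with the number of vertices of $G$ and with the complexity of its coordinates. These results leave the following questions open.

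**Question 1.1.**

1. Given $k$, is there a $d$ such that every algebraic $k$-polytope is a face of a projectively unique $d$-polytope, and what is the least such $d$? For $k\ge3$, does every algebraic $k$-polytope at least have a stamp of dimension $k+1$?
2. Which convex bodies in $\mathbb R^d$ are limits of projectively unique polytopes?

We answer both by means of one theorem.

**Theorem 1.2.** *Let $d\ge4$, and let $Q\subseteq T$ be $d$-polytopes with $Q$ algebraic. Assume that $\partial Q\cap\operatorname{int}T$ is connected and that its closure contains every vertex of $Q$. Then there is a projectively unique $d$-polytope $P$ such that $Q\subseteq P\subseteq Q\cup\operatorname{int}T$ and every vertex of $Q$ is a vertex of $P$.*

It has the following consequences.

1. For $k\ge3$, every algebraic $k$-polytope is a facet of a projectively unique $(k+1)$-polytope; see Corollary 6.2. This strengthens both the theorem of Below and Dobbins and that of Adiprasito and Padrol, with the optimal dimension.
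2. For $d\ge4$, every convex body in $\mathbb R^d$ is a limit of projectively unique polytopes; see Corollary 6.3.

In particular, Shephard's list of projectively unique 4-polytopes (see [AZ]) is incomplete, although our concern here is shape rather than number.

The main tool comes from Novik and Zheng [NZ]. Their merging operation joins two polytopes across a simplex so that facets of one fuse with facets of the other. They use this to preserve local properties of face lattices. We use it to transmit equations, since a fused facet is spanned by the vertices on either side of the joint. Their merge divides the five facets of a 4-simplex as $1+4$, and one summand can still be moved by the diagonal torus. We divide them as $2+3$. The possible fusions are then the edges of $K_{2,3}$. Five fusions remove the torus, and a 4-cycle among them imposes an equation.

Other ingredients are borrowed as well. Encoding arithmetic in 4-polytopes by gluing blocks is due to Richter-Gebert [RG], and the arithmetic itself goes back to von Staudt. Determining vertices successively from a frame is the method of [AZ, AP]. Definition 2.2 follows the slack-matrix viewpoint of [GMTW].

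Section 2 collects conventions and two lemmas. Section 3 is a warm-up that reduces Theorem 1.2 to dimension four. Section 4 introduces the merging operation, and Section 5 constructs the polytopes to be merged. Section 6 proves the theorem and derives its consequences.

## 2 Preliminaries

We identify a $d$-polytope with the pointed cone over it in $\mathbb R^{d+1}$. Vertices are then vectors, and facets are linear functionals that are nonnegative on the polytope. Both are defined up to positive factors. Two facets are *adjacent* if they share a ridge.

A *realization* of $P$ is a polytope $\tilde P$ with an isomorphism of face lattices, written $v\mapsto\tilde v$ on vertices and $f\mapsto\tilde f$ on facets. To prove that $P$ is projectively unique, it suffices to find for each realization an invertible linear map $\phi$ with $\tilde v\in\mathbb R\,\phi(v)$ for all vertices $v$. Indeed, split the vertices into $V_+$ and $V_-$ by the sign of the factor. Each $\tilde f\circ\phi$ is a multiple of $f$, so each facet contains $V_+$ or $V_-$. The spans of $V_+$ and $V_-$ are therefore complementary, and we may change the sign of $\phi$ on the second.

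Suppose a realization has been normalized by a linear map. We call a vertex $v$ *pinned* if $\tilde v\in\mathbb Rv$. We call a line $vw$ *pinned* if $\tilde v,\tilde w$ have the same span as $v,w$.

**Lemma 2.1.** *Let $\mathcal A$ be a set of facets of a polytope, one of which is negative at a vector $p$. Suppose that every facet outside $\mathcal A$ that is adjacent to a member of $\mathcal A$ is nonnegative at $p$. Then all remaining facets outside $\mathcal A$ are positive at $p$.*

*Proof.* Regard $p$ as a linear function on the dual polytope. The vertices where it is negative induce a connected graph, so they all belong to $\mathcal A$. A vertex where it vanishes is not a minimum, so it has a neighbor where $p$ is negative. ∎

**Definition 2.2.** Let $B$ be a 4-polytope with a distinguished set of *essential* facets. A *copy* of $B$ assigns a vector $\tilde v\in\mathbb R^5$ to each vertex and a functional $\tilde f$ to each essential facet, so that $\tilde f(\tilde v)$ and $f(v)$ always have the same sign. We say that $B$ is *firm* if

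- every vertex lies on four linearly independent essential facets, and
- for every copy there is an invertible linear map $\phi$ such that each $\tilde v$ is a nonzero multiple of $\phi(v)$.

Suppose that the vertices of a firm polytope $B$ are among those of a 4-polytope $P$, and that its essential facets are nonnegative on $P$. Then they are facets of $P$, and every realization of $P$ restricts to a copy of $B$.

To *subdivide* a face $\sigma$ of positive dimension is to add an algebraic point $b_\sigma$ very close to a relative interior point of $\sigma$. The new point lies beyond the facets containing $\sigma$ and beneath all others. Suppose that we subdivide, in order of decreasing dimension, all members of an upward closed family $\mathcal U$ of proper faces. The proper faces of the result are the joins $\rho*b_{\sigma_1}*\dots*b_{\sigma_k}$, where $\rho\notin\mathcal U$ is a possibly empty face and $\rho\subset\sigma_1\subset\dots\subset\sigma_k$ with all $\sigma_i\in\mathcal U$ [ES].

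We also use *connected sums* [RG, Section 3.2]. Given two algebraic polytopes with a simplex facet each, an algebraic projective image of the second can be attached to the first, arbitrarily close to that facet. All other proper faces of both are retained.

In Theorem 1.2 we may assume that all vertices of $Q$ lie on $\partial T$. To arrange this, intersect $T$ with half-spaces that support $Q$ at single vertices. This removes only finitely many points from $\partial Q\cap\operatorname{int}T$. We call $(Q,T)$ *admissible* if it satisfies the hypotheses of the theorem and this additional condition. For an admissible pair, the last assertion of the theorem follows from $Q\subseteq P\subseteq Q\cup\operatorname{int}T$.

**Lemma 2.3.** *Let $(Q,T)$ be admissible. There is an algebraic polytope $Q'$ with $Q\subseteq Q'\subseteq Q\cup\operatorname{int}T$ and a set of simplex facets of $Q'$, called the core, with the following properties.*

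1. *The core is connected under adjacency, and its members lie in $\operatorname{int}T\setminus Q$.*
2. *Every vertex of $Q'$ outside $Q$ lies in a core facet.*
3. *For each vertex $v$ of $Q$, there is a simplex facet $F_v$ that is adjacent to a core facet and satisfies $F_v\cap Q=\{v\}$.*

*Proof.* Subdivide all proper faces of $Q$ that meet $\operatorname{int}T$, and let $N$ be the set of new vertices. By hypothesis, $N$ induces a connected graph, and every vertex of $Q$ has a neighbor in $N$.

Next subdivide all proper faces of positive dimension that contain a vertex of $N$. Let the core consist of the resulting facets that contain a vertex of $N$. These correspond to complete flags starting in $N$, which gives (2). They have no vertex in $Q$ or on $\partial T$, so they lie in $\operatorname{int}T\setminus Q$.

The facets at any one vertex are connected under adjacency. For an edge $vw$ with $w\in N$, two flags $(v,vw,\dots)$ and $(w,vw,\dots)$ that differ only in their first entry give adjacent facets. Taking $v\in N$ proves (1), and taking $v\in Q$ proves (3). ∎

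## 3 A warm-up: reduction to dimension four

Above dimension four we can work with facets that are projectively unique themselves. The argument is dual to the use of chains of triangles in the study of indecomposable polytopes [Sh].

**Proposition 3.1.** *If $d\ge5$ and Theorem 1.2 holds in dimension $d-1$, then it holds in dimension $d$.*

*Proof.* Let $(Q,T)$ be admissible and take $Q'$ from Lemma 2.3. Tilt the hyperplane of each $F_v$ slightly about $v$. Move all other facet hyperplanes slightly so that they miss $Q$. Generic algebraic choices give a simple polytope $C\supseteq Q$. Adjacent facets remain adjacent, and core facets remain in $\operatorname{int}T$. Each vertex $v$ of $Q$ now lies in the relative interior of $F_v$.

Let $\mathcal F$ and $\mathcal R$ be the sets of facets and ridges of $C$ that meet a core facet. For $R\in\mathcal R$, choose an algebraic $(d-2)$-polytope $G_R\subset\operatorname{relint}R\cap\operatorname{int}T$ with $d$ vertices in general position. These vertices form a projective frame of the span of $R$. For $F\in\mathcal F$, put $T_F=F\cap T$. Let $Q_F$ be the convex hull of all $G_R$ with $R\subset F$, together with $v$ if $F=F_v$. At least two ridges occur, so $Q_F$ has dimension $d-1$.

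The boundary of $T_F$ meets $Q_F$ in pairwise disjoint faces of $Q_F$, namely the $G_R$ and possibly $v$. Their complement in $\partial Q_F$ is connected by Alexander duality, and its closure contains every vertex. So there is a projectively unique polytope $P_F$ with $Q_F\subseteq P_F\subseteq Q_F\cup\operatorname{relint}T_F$.

Let $P$ be the convex hull of all $P_F$. Then $Q\subseteq P\subseteq Q\cup\operatorname{int}T$. Each $P_F$ is a facet of $P$, since it meets $\partial F$ only in the polytopes $G_R$.

In a realization of $P$, the facet $\tilde P_F$ is the image of $P_F$ under a linear map $\phi_F$ defined on the span of $F$. If $F\cap F'\in\mathcal R$, then $\phi_F$ and $\phi_{F'}$ agree up to a scalar on the span of that ridge. Choose one such pair with $F$ in the core. After rescaling, the two maps combine into an invertible map of $\mathbb R^{d+1}$, which we normalize to be the identity.

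Suppose that $\phi_F$ and $\phi_{F'}$ are scalar, with $F$ in the core, and that $F,F',F''$ are distinct facets with a common point. Then $\phi_{F''}$ is scalar on two distinct hyperplanes of its domain. These intersect nontrivially, so $\phi_{F''}$ is scalar. Since $C$ is simple, repeating this step reaches every neighbor of $F$. Since the core is connected, it reaches all of $\mathcal F$. Thus all vertices of $P$ are pinned. ∎

## 4 The merging operation

In this section and the next, polytopes have dimension four unless stated otherwise.

### 4.1 The definition and basic properties

A *socket* of $P$ is a pair of simplex facets $\{u,w_1,w_2,w_3\}$ and $\{u',w_1,w_2,w_3\}$ such that each edge $w_kw_l$ lies in at least four facets. The set $S=\{u,u',w_1,w_2,w_3\}$ is a basis of $\mathbb R^5$. Let $\lambda_u,\lambda_{u'},\lambda_1,\lambda_2,\lambda_3$ be the dual basis, so that the two facets are $\lambda_{u'}$ and $\lambda_u$.

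For $x\in\{u,u'\}$ and $k\in\{1,2,3\}$, the other facet through the triangle $S\setminus\{x,w_k\}$ has the form
$$f_{xk}=\lambda_k+\rho_{xk}\lambda_x .$$
Here $\rho_{xk}>0$, since otherwise an edge of $w_1w_2w_3$ would lie in only three facets. We call these six facets the *seams*.

**Definition 4.1.** A *plug* for this socket is a firm polytope $B$ such that

1. $S$ consists of vertices of $B$, and $\lambda_1,\lambda_2,\lambda_3$ are non-essential simplex facets of $B$;
2. all six seams are nonnegative on $B$;
3. the four seams with $k\in\{1,2\}$ and at least one seam with $k=3$ are *fused*, meaning that each vanishes at some vertex of $B$ outside $S$.

The *merge* of $P$ and $B$ is $P\triangleright B=\operatorname{conv}(P\cup B)$.

As in [NZ, Definition 4.1], a fused seam is a facet of both summands, and these two facets become a single facet of the merge.

**Lemma 4.2.** *Every facet of $P$ other than $\lambda_u,\lambda_{u'}$ is nonnegative on $B$. Unless it is a seam, it is positive at all vertices of $B$ outside $S$. Every facet of $B$ other than $\lambda_1,\lambda_2,\lambda_3$ is nonnegative on $P$. All vertices of $P$ and $B$ are vertices of $P\triangleright B$.*

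*Proof.* A vertex of $B$ outside $S$ is not in the cone spanned by $S$, so $\lambda_u$ or $\lambda_{u'}$ is negative on it. Lemma 2.1 gives the first two assertions.

The other facet of $B$ through $S\setminus\{x,w_k\}$ is $\lambda_x+\sigma\lambda_k$ for some $\sigma\ge0$. It contains a vertex with $\lambda_k>0$. Evaluating $f_{xk}$ there gives $\sigma\rho_{xk}\le1$. On $P$ we therefore have
$$\lambda_x+\sigma\lambda_k\ge(1-\sigma\rho_{xk})\lambda_x\ge0 .$$
Some $\lambda_k$ is negative at each vertex of $P$ outside $S$, so Lemma 2.1 gives the third assertion.

In particular, the essential facets of $B$ survive. They show that the merge is pointed and that the vertices of $B$ remain vertices. A vertex of $P$ outside $S$ keeps all of its facets, so it also remains a vertex. ∎

### 4.2 Passing information through a merge

Let $(a,b,c,a')$ and $(u,y,u')$ be disjoint paths in $P$. Suppose that each edge of the first spans a simplex facet with each edge of the second. If $bc$ lies in at least four facets, we obtain a socket with $(w_1,w_2,w_3)=(b,c,y)$. We call it the *socket at $y$ over $(a,b,c,a')$*. Writing brackets for determinants, put
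$$\theta(a,b,c,a';y,u')=[a'bcyu']\,a\wedge b\wedge c-[abcyu']\,a'\wedge b\wedge c\ \in\ \textstyle\bigwedge^3\mathbb R^5 .$$
Note that $\theta\wedge y\wedge u'=0$.

**Theorem 4.3.** *Let $B$ be a plug for this socket. Let $\hat P$ be a polytope whose vertices include those of $P\triangleright B$ and whose facets include the seams and the essential facets of $B$. In any realization of $\hat P$ the following hold.*

1. *If $a,b,c,a'$ and the line $uy$ are pinned, then $\theta(a,b,c,a';y,u')\wedge\tilde y\wedge\tilde u'=0$.*
2. *If all vertices of $P$ are pinned, then so are all vertices of $B$.*

*Proof.* By firmness, some $\phi$ carries the vertices of $B$ to multiples of their counterparts. A fused seam is spanned by vertices of $B$, so $\tilde f_{xk}\circ\phi$ is a nonzero multiple of $f_{xk}$.

(1) The vertex $a$ lies on $f_{u2}$ and $f_{u'2}$. Hence both $a$ and $\phi^{-1}(\tilde a)$ satisfy $\rho_{u2}\lambda_u=\rho_{u'2}\lambda_{u'}$. Likewise, $a'$ and $\phi^{-1}(\tilde a')$ satisfy $\rho_{u1}\lambda_u=\rho_{u'1}\lambda_{u'}$. By Cramer's rule,
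$$[abcyu'][a'bcyu]=\kappa\,[abcyu][a'bcyu'],\qquad \kappa=\frac{\rho_{u'2}\,\rho_{u1}}{\rho_{u2}\,\rho_{u'1}} .$$
This equation is invariant under linear maps and under rescaling of each vector. So it also holds with tildes on all seven vectors and the same $\kappa$.

The four original brackets are nonzero, because $a$ and $a'$ lie on neither facet of the socket. By assumption, $\tilde y\wedge\tilde u$ is a nonzero multiple of $y\wedge u$. Eliminating $\kappa$ gives
$$[abc\tilde y\tilde u'][a'bcyu']=[abcyu'][a'bc\tilde y\tilde u'],$$
which is the assertion.

(2) Now $\phi$ is diagonal in the basis $S$. Each seam is spanned by vertices of $P$, so $\phi$ preserves each fused $f_{xk}$ up to a factor. Thus $\phi$ has the same eigenvalue on $x$ and on $w_k$. Five edges of $K_{2,3}$ form a connected spanning graph, so $\phi$ is scalar. ∎

Call a list of nine quadruples *good* for a line $yu'$ if the nine trivectors $\theta(\,\cdot\,;y,u')$ are linearly independent. Since $\bigwedge^2\mathbb R^5$ has dimension ten, we obtain the following.

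**Corollary 4.4.** *Suppose that the hypotheses of Theorem 4.3 hold for the sockets at $y$ over nine quadruples forming a good list for $yu'$. If these quadruples and the line $uy$ are pinned, then the line $yu'$ is pinned.*

Put $\gamma(x,y)=(1,x,x^2,y,y^2)$.

**Lemma 4.5.** *Let $\Sigma$ be $\mathbb R^5$ or the surface $\gamma(\mathbb R^2)$, and let $p,q\in\Sigma$ be linearly independent. A generic list of nine quadruples in $\Sigma$ is good for $pq$.*

*Proof.* Goodness is a Zariski open condition, and $\Sigma$ is irreducible. So it suffices to show that the values of $\theta$ span a space of dimension nine. For $a\in\{p,q\}$ we have $\theta=[a'bcpq]\,a\wedge b\wedge c$, and the bracket is nonzero for generic $a',b,c$. By continuity, the span contains $p\wedge b\wedge c$ and $q\wedge b\wedge c$ for all $b,c\in\Sigma$. Since $\Sigma$ spans $\mathbb R^5$, these trivectors span a space of dimension nine. ∎

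## 5 Building blocks

### 5.1 Firm subpolytopes of products of polygons

On $\gamma(\mathbb R^2)$, a functional is a polynomial $\alpha(x)+\beta(y)$ with $\alpha$ and $\beta$ of degree at most two. The functionals $(x-x_0)^2+(y-y_0)^2$ show that every finite subset of this surface is in convex position. We identify an axis-parallel ellipse with a functional that is negative inside it. Translations of the plane act by linear maps of $\mathbb R^5$.

**Theorem 5.1.** *Let $D\subset\mathbb R^2$ be bounded, and let $X\subset D$ be a finite set of algebraic points. There is a finite set $Y$ of algebraic points outside $D$ such that $\operatorname{conv}\gamma(X\cup Y)$ is firm. Each essential facet depends on only one of $x,y$, or is an ellipse disjoint from $D$.*

We first isolate the arithmetic. Consider relations of the two forms
$$\text{(A)}\quad \xi_1+\xi_2=\xi_3+\xi_4,\qquad\qquad \text{(B)}\quad \xi^2+\eta^2=m^2\ \text{ or }\ m^2+1,$$
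where $m\ge2$ is an integer.

**Lemma 5.2.** *Every finite set of real algebraic numbers lies in a set $\Xi\supseteq\mathbb Z$ of real algebraic numbers, consisting of finitely many cosets of $\mathbb Z$, that admits a finite list of valid relations (A), (B) with the following property.*

*Let $\varphi,\psi:\Xi\to\mathbb R$ be increasing maps that fix $0$, commute with $\xi\mapsto\xi+1$, and preserve the listed relations (A). Suppose that $(\varphi(\xi),\psi(\eta))$ and $(\psi(\xi),\varphi(\eta))$ satisfy each listed relation (B). Then $\varphi$ and $\psi$ are the identity.*

*Proof.* Relations (A) force the two maps to respect any given sum, difference or halving. To force an inversion of $z\ne0$, introduce
$$\xi=\tfrac12(z-1/z),\qquad \xi'=\tfrac12(z+1/z),\qquad \eta=\sqrt{m^2-\xi^2}>0$$
for a large $m$. List the relations $\xi'+\xi=z$, $\xi'=\xi+1/z$, $\xi^2+\eta^2=m^2$ and $\xi'^2+\eta^2=m^2+1$. They give $\varphi(z)\varphi(1/z)=1$, and similarly for $\psi$.

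For $z\ne0,-1$, Hua's identity $z^2=(1/z-1/(z+1))^{-1}-z$ reduces squaring to these operations. Squaring in turn gives multiplication.

For each given number $\zeta$, list the steps that evaluate an integer polynomial vanishing at $\zeta$. Also list the steps that compute two rationals isolating $\zeta$ from the other roots. By monotonicity, both maps fix $\zeta$. They then fix all intermediate values, including the positive square roots $\eta$. Let $\Xi$ be the union of the cosets of all numbers used. ∎

*Proof of Theorem 5.1.* Apply Lemma 5.2 to the coordinates of $X$. For $j\in\Xi$, let $j^-$ and $j^+$ be its neighbors in $\Xi$.

**The construction.** Suppose that $t<s<s'<t'$ and $s+s'=t+t'$. The *chord ellipse* of the pairs $\{s,s'\}$ and $\{t,t'\}$ is
$$(x-t)(x-t')+(s-t)(t'-s)y^2 .$$
We mark on it the points of $\{s,s'\}\times\{\pm1\}$ and $\{t,t'\}\times\{0\}$. Our *models* are the following ellipses and their reflections in the line $x=y$.

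- (a) For each $j\in\Xi\cap[0,1)$, the ellipse through the marked points $\{0,0^+\}\times\{j^-,j^+\}$ and $(-1,j)$.
- (b) The chord ellipses of $\{0,1\},\{-1,2\}$ and of $\{-1,1\},\{-2,2\}$.
- (c) The ellipses $(2x-1)^2+(2y-1)^2=50$ and $(2x-1)^2+y^2=50$, with their lattice points marked.
- (d) The chord ellipses of $\{\xi,l\},\{\xi+1,l-1\}$ for $\xi\in\Xi\cap(0,1)$ and $l\in\{-2,-1,0,3,4,5\}$.
- (e) For each listed relation (A), the chord ellipse of $\{\xi_1-k,\xi_2+k\},\{\xi_3-2k,\xi_4+2k\}$ for one large integer $k$.
- (f) For each listed relation (B), the corresponding circle, with its lattice points and $(\xi,\eta)$ marked.

In every case the marked points span the hyperplane of the ellipse. In (f) the lattice points alone span it.

Let $\mu$ be the number of models, and choose an integer $r$ such that all of them lie in $[-r,r]^2$. Put $M=100r$ and
$$\Lambda=\{(i,j)\in\mathbb Z^2: j\equiv Mi \pmod{M^2+1}\}.$$
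Distinct points of $\Lambda$ differ by at least $M$ in some coordinate. Every horizontal or vertical lattice line meets $\Lambda$ in a progression of difference $M^2+1$.

Number the models modulo $\mu$. To each *anchor* $(i,j)\in\Lambda$, translate the model numbered $\lfloor i/(M^2+1)\rfloor+\lfloor j/(M^2+1)\rfloor$. These translates are pairwise disjoint. Put $C=5\mu(M^2+1)$. On each such lattice line, every model is anchored at least three times between the coordinates $r$ and $C$.

After an integer translation of $D$ and $X$, choose an integer $n$ with $D\subset(C+r,n-r)^2$. Put $I=\Xi\cap[0,n]$. A *hole* is a translate whose anchor has $\min(i,j)\le C$ and whose marked points lie in $[0,n]^2$. Let $Y$ consist of the points of $I\times I$ with $\min(x,y)\le C+r$ that are not inside a hole.

The essential facets are the holes and the *strips*
$$(x-i)(x-i^+)\quad (i\in I\setminus\{n\}),\qquad x(n-x),$$
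together with the corresponding functionals in $y$. Each column of vertices lies on two vertical strips, and each row on two horizontal strips. This gives the first condition of firmness.

On any horizontal line, the holes cover at most $(2r+1)^2(5\mu+2)<C/100$ of the points with integer abscissa in $[0,C]$. The same holds for vertical lines. Hence every row and column has many vertices lying on no hole, and any two rows have vertices in a common column.

Now fix a copy of the polytope.

**Step 1: the copy is a product.** Three cyclically consecutive horizontal strips are independent in the copy, since their values at three suitable vertices form a triangular matrix.

Let $j\in I$ with $0<j<n$. Let $h_1,h_2$ be the strips of row $j^-$, and let $h_3,h_4$ be those of row $j^+$. Take a hole $c$ of type (a) for row $j$, and let $g$ be the vertical strip through its rectangle. The two marked vertices in row $j^+$ are independent in the copy. Their annihilator is spanned by the independent functionals $\tilde g,\tilde h_3,\tilde h_4$. The same applies to row $j^-$, so
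$$\tilde c\in\langle\tilde g,\tilde h_1,\tilde h_2\rangle\cap\langle\tilde g,\tilde h_3,\tilde h_4\rangle .$$
Since $\tilde c\notin\langle\tilde g\rangle$, the five strips span at most four dimensions.

Do this for three such holes, and choose from each a marked vertex in row $j^+$. The values of the three vertical strips at these vertices form a matrix with zero diagonal and positive off-diagonal entries. Such a matrix is invertible. If $\tilde h_1,\dots,\tilde h_4$ were independent, their span would contain all three vertical strips. The matrix would then have rank at most two, since $\tilde h_3$ and $\tilde h_4$ vanish on the row.

Hence any four consecutive horizontal strips are dependent, and all horizontal strips span a 3-dimensional space $H$. Likewise, the vertical strips span a 3-dimensional space $G$. The invertible matrix shows that $\dim(G+H)=5$. So $G\cap H$ is spanned by one functional $\omega$, which is nonzero at some vertex.

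The restriction of a vertex to $H$ is determined, up to a positive factor, by its row. Its restriction to $G$ is determined in the same way by its column. Thus the sign of $\omega$ is constant on rows and on columns, and hence constant. After rescaling, the vertex $(i,j)$ of the copy is $(1,\mathbf a_i,\mathbf b_j)$ with $\mathbf a_i,\mathbf b_j\in\mathbb R^2$. The strips show that the $\mathbf a_i$ are the vertices of a convex polygon, in the order of $I$, and likewise the $\mathbf b_j$.

In the copy, each hole is a sum $\alpha(\mathbf a)+\beta(\mathbf b)$ of affine functions. Neither summand is constant, since no hole contains a whole row or column. A translated chord ellipse therefore forces $\mathbf a_{s'}-\mathbf a_s$ to be parallel to $\mathbf a_{t'}-\mathbf a_t$.

**Step 2: integer indices.** Put $\mathbf d_i=\mathbf a_{i+1}-\mathbf a_i$ for integers $i$. The first model in (b) gives $\mathbf d_{i-1}+\mathbf d_{i+1}=\tau_i\mathbf d_i$. The second says that $\tau_{i-1}\mathbf d_{i-1}+\tau_i\mathbf d_i$ is parallel to $\mathbf d_{i-1}+\mathbf d_i$. So all $\tau_i$ equal one number $\tau$. Let $\tau'$ be the corresponding number for the $\mathbf b_j$.

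Consider a hole of type (c), with indices taken relative to its anchor. Its marked points come from $1+49=25+25$. We have $\alpha(\mathbf a_0)=\alpha(\mathbf a_1)$. With $\delta=\alpha(\mathbf a_2)-\alpha(\mathbf a_1)$, the recurrence gives
$$\alpha(\mathbf a_3)-\alpha(\mathbf a_1)=(1+\tau)\delta,\qquad \alpha(\mathbf a_4)-\alpha(\mathbf a_3)=(\tau^2-1)\delta .$$
The first difference is nonzero, because $\mathbf a_0,\mathbf a_1,\mathbf a_3$ are not collinear. So $\tau\ne-1$, and the second difference is $\tau-1$ times the first. Similarly $\tau'\neq-1$.

The differences of $\beta$ at the marked points are the negatives of these, in reverse order. The first ellipse in (c) thus gives $(\tau-1)(\tau'-1)=1$. For the second ellipse, use the subsequence $\mathbf b_{2k-1}$, whose recurrence has constant $\tau'^2-2$. This gives $(\tau-1)(\tau'^2-3)=1$. Hence $\tau=\tau'=2$. After affine changes of coordinates, $\mathbf a_i=\mathbf b_i=(i,i^2)$ for all integers $i\in I$.

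**Step 3: the remaining indices.** Let $\xi,\xi+1\in I\setminus\mathbb Z$, and write $\mathbf a_\xi=(s,t)$ and $\mathbf a_{\xi+1}=(s',t')$. By the holes of type (d), the expression
$$(s-l)\bigl(t'-(l-1)^2\bigr)-(t-l^2)(s'-l+1)$$
vanishes for three values of $l$. It has degree at most two in $l$, so it vanishes identically. The coefficient of $l^2$ gives $s'=s+1$. Substituting $l=s$ and $l=s'+1$ gives $t=s^2$ and $t'=s'^2$.

Thus $\mathbf a_\xi=(\varphi(\xi),\varphi(\xi)^2)$, where $\varphi$ fixes the integers and commutes with integer translations. By convexity, $\varphi$ is increasing. Define $\psi$ in the same way from the $\mathbf b_j$.

Parallel chords of a parabola have equal sums of abscissas. So the holes of type (e) show that both maps preserve the relations (A). A hole of type (f) is determined by its lattice points, so it yields the relation (B). By Lemma 5.2, $\varphi$ and $\psi$ are the identity. ∎

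### 5.2 Plugs and a starting block

**Lemma 5.3.** *Every socket of an algebraic polytope has an algebraic plug.*

*Proof.* Use the plane coordinates $s=x+y$ and $t=x-y$, and take the five points
$$u=(2,0),\quad u'=(-2,0),\quad w_1=(-1,2),\quad w_2=(1,2),\quad w_3=(0,-2).$$
They give a basis of $\mathbb R^5$. Up to positive factors, $\lambda_1,\lambda_2,\lambda_3$ are the ellipses
$$s^2+t^2-4-\tfrac12st,\qquad s^2+t^2-4+\tfrac12st,\qquad s^2+t^2-4-\tfrac12t .$$

On the first ellipse, the other two expressions equal $st$ and $t(s-1)/2$. Both are positive near $u$ when $t>0$, and near $u'$ when $t<0$. At such a point near $u$ we have $\lambda_u>0$, and hence $\lambda_{u'}<0$ by convex position. Near $u'$ the signs are reversed. The symmetry $s\mapsto-s$ gives the same conclusions on the second ellipse.

So for each $z\in\{u,u'\}$ and $k\in\{1,2\}$, the ellipse $\lambda_k$ has a point where $\lambda_z<0$ and the other three coordinates are positive. Let $\rho_{zk}$ be the parameters of the given socket. For a small rational $\varepsilon>0$, choose a nearby algebraic point $p_{zk}$ on the ellipse $\lambda_k+\varepsilon\rho_{zk}\lambda_z$. At each $p_{zk}$, the three $\lambda_l$ are positive and all four new ellipses are nonnegative.

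Apply Theorem 5.1 to these nine points, with $D$ a disk containing all seven ellipses. In the resulting polytope, $\lambda_1,\lambda_2,\lambda_3$ are non-essential simplex facets. Replace the coordinates $\lambda_1,\lambda_2$ by $\lambda_1/\varepsilon,\lambda_2/\varepsilon$. Multiply $\lambda_3$ by the maximum of $-\rho_{z3}\lambda_z(p)/\lambda_3(p)$ over $z\in\{u,u'\}$ and all vertices $p$ outside the basis. This maximum is positive. Identifying the new coordinates with those of the socket gives a plug. ∎

A *track* is a path with 184 vertices. All vertices except the two ends are *inner*, and the middle 180 are *deep*. We cut the deep vertices into 45 consecutive quadruples and group these into five lists of nine.

**Lemma 5.4.** *There is an algebraic polytope $B_0$, obtained from a firm polytope by adding one vertex $v$ and retaining all old vertices and essential facets, with the following properties. It has a track $g=(g_1,\dots,g_{184})$ and further vertices $p,q,r$, all different from $v$, such that*

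1. *each $\{g_i,g_{i+1},p,q\}$ is a non-essential simplex facet;*
2. *the edge $qv$ lies only in simplex facets, and its link is the cycle $(g_1,\dots,g_{184},r)$;*
3. *all five lists of $g$ are good for $qv$.*

*Proof.* On the curve $(x,y)=(t,t+t^2+t^3)$, the functions $1,x,x^2,y$ span the polynomials of degree at most three, and
$$x^2+y^2+2x-2y=3t^4+2t^5+t^6 .$$
Subtract from this functional its cubic interpolant at four parameters $t_i$ near $0$. The result is an ellipse whose sign on the curve near $0$ is that of $\prod(t-t_i)$.

Choose $g_1,\dots,g_{184},p,q,r$ on the curve in this order, with rational parameters near $0$. Then each of the sets $\{g_i,g_{i+1},p,q\}$ and $\{g_i,g_{i+1},q,r\}$ lies on an ellipse with all the other points outside it. By Lemma 4.5, a small algebraic perturbation of the $g_i$ in the plane makes the five lists good for $qr$. Apply Theorem 5.1 with $D$ containing all these ellipses.

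The facets through $qr$ form a cycle, in which the facets $\{g_i,g_{i+1},q,r\}$ form a proper interval. Such an interval can be cut off from the dual polygon by a line. Hence there is an algebraic point $v$, arbitrarily close to the midpoint of $qr$, that is beyond exactly these facets and beneath all others. Adding $v$ gives (1) and (2). Statement (3) follows by continuity. ∎

## 6 Applications

### 6.1 The proof of the main theorem

*Proof of Theorem 1.2.* By Proposition 3.1 we may assume that $d=4$. Let $(Q,T)$ be admissible and take $Q'$ from Lemma 2.3. Call the vertices of $Q'$ outside $Q$ *active*. They induce a connected graph, and every vertex of $Q$ has an active neighbor. All subdivisions below use points of $\operatorname{int}T$ and are as shallow as needed.

**Step 1: attaching the starting block.** Subdivide a core facet $\{x_1,x_2,x_3,x_4\}$ by a point $n_1$. Then subdivide $\{n_1,x_2,x_3,x_4\}$ by $n_2$, and continue in this way with $n_3$ and $n_4$. We obtain a facet $F=\{n_1,n_2,n_3,n_4\}$, each edge of which forms a triangle with the active vertex $x_4$. Inside $\operatorname{int}T$, form the connected sum with $B_0$, identifying $F$ with the facet $\{q,v,r,g_1\}$.

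**Step 2: tracks.** Call a proper face *active* if it contains an active vertex. Subdivide all active faces of positive dimension. In the result, mark the following edges:

- the edge $qv$;
- the edges $xb_e$, where $e$ is an active edge and $x$ is an endpoint of $e$;
- the edges $b_tb_\sigma$, where $t$ is an active 2-face and $\sigma\supset t$ is a facet.

Marked edges lie only in simplex facets, and no two of them lie in a common triangle. Call two marked edges *opposite* if they span a facet. The edge $b_tb_\sigma$ is opposite to $xb_e$ exactly when $e\subset t$, and to $qv$ exactly when $qv\subset t$.

The opposition graph is connected. Indeed, the edges and 2-faces at an active vertex have a connected incidence graph, the active vertices induce a connected graph, and $qv$ lies in an active triangle. Moreover, every vertex outside $B_0$ is an endpoint of a marked edge, and so is $v$.

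Subdivide each marked edge repeatedly so that it becomes a track. Call the resulting polytope $R$. All edges of one such track have the same link. This link is a cycle, and it contains the opposite tracks as subpaths.

Let $e_0$ be the track from $q$ to $v$. Its link contains $g$. We define the link of $g$ to be the path formed by $pq$ and $e_0$. Every edge of this path spans a simplex facet with every edge of $g$.

If $e_0$ is close enough to the segment $qv$, the lists of $g$ are good for all lines of $e_0$. The inner vertices of the new tracks lie only in simplex facets, so they can be perturbed freely. By Lemma 4.5, we may assume that every list of every new track is good for every edge of its link.

**Step 3: merging.** Order the tracks as $g,e_0,e_1,\dots$ so that each $e_i$ with $i\ge1$ is opposite to an earlier $e_j$. Color the vertices of each link with five colors, so that vertices at distance one or two in that link get different colors.

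For each track, consider every vertex $y$ of degree two in its link that is not an inner vertex of an earlier track. Select the nine sockets at $y$ over the list indexed by the color of $y$.

We claim that facets from different selected sockets share at most two vertices. There are three cases.

- The sockets use different quadruples of the same track. Then only link vertices can be shared.
- They use the same quadruple. Then the coloring makes their link edges disjoint.
- They belong to different tracks. Then each facet of the earlier socket contains two deep vertices of the earlier track, while the facets of the later socket contain none.

Thus no facet of a selected socket is a facet or a seam of another one. Nor is it an essential facet of the starting block.

Merge a plug from Lemma 5.3 into each socket in turn, and call the result $P$. By Lemma 4.2, each merge leaves the remaining sockets and their seam functionals unchanged. It also retains all vertices, all seams and all earlier essential facets. Hence Theorem 4.3 applies to every selected socket, with $\hat P=P$.

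**Step 4: the position of $P$.** We must show that the vertices added in Step 3 lie in $\operatorname{int}T$. Let $f$ be a facet of $T$, and let $\rho$ be the possibly empty face of $Q'$ on which it vanishes. Then $f$ is a combination, with positive coefficients, of all facets $\sigma\supseteq\rho$ of $Q'$. These facets span the annihilator of $\rho$. So $f$ remains such a combination after any sufficiently small perturbation of them within that annihilator.

The face $\rho$ lies in $Q$ and has not been subdivided. Among the facets of $R$ that arise from $\sigma$, choose one, $\sigma'$, that contains $\rho$ and no deep vertex. This is possible by using end edges of the tracks. If our subdivisions are shallow enough, each $\sigma'$ is so close to $\sigma$ that $f$ is a positive combination of the $\sigma'$.

Every facet or seam of a selected socket contains a deep vertex of $R$, so no $\sigma'$ is among them. By Lemma 4.2, each $\sigma'$ is positive at all vertices added in Step 3. Hence so is $f$. This proves $Q\subseteq P\subseteq Q\cup\operatorname{int}T$.

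**Step 5: uniqueness.** Take a realization of $P$. By firmness, we can normalize it so that all vertices of $B_0$ other than $v$ are pinned. In particular, $g$ and the line $pq$ are pinned. Applying Corollary 4.4 along the link of $g$ pins all lines of $e_0$.

We now show by induction on $i$ that all lines of $e_i$ and of its link are pinned. For $i\ge1$, the track $e_i$ lies in the link of an earlier track, so its lines are pinned. Each inner vertex of $e_i$ is the intersection of two of these lines, so its quadruples are pinned as well.

The link of $e_i$ contains an earlier track, and hence a pinned line. Walk around the link starting from this line. At an inner vertex of an earlier track, the next line is already pinned. At any other vertex, Corollary 4.4 pins it. This completes the induction.

Every new track lies in the link of an opposite track, and every vertex of that link lies on two distinct pinned lines. So all vertices of $R$ are pinned. By Theorem 4.3(2), all vertices of the plugs are pinned too. Hence $P$ is projectively unique. ∎

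### 6.2 Facets and approximation

**Corollary 6.1.** *Let $d\ge4$, let $Q$ be an algebraic $d$-polytope with a facet $G$, and let $\varepsilon>0$. There is a projectively unique $d$-polytope within Hausdorff distance $\varepsilon$ of $Q$ that has $G$ as a facet and has all vertices of $Q$ among its vertices.*

*Proof.* Obtain $T$ by moving every facet hyperplane of $Q$, except that of $G$, slightly outward. Then $\partial Q\cap\operatorname{int}T=\partial Q\setminus G$, so Theorem 1.2 applies. ∎

**Corollary 6.2.** *Let $k\ge3$. A $k$-polytope is projectively equivalent to a facet of a projectively unique $(k+1)$-polytope if and only if it is projectively equivalent to an algebraic polytope.*

*Proof.* Necessity was noted in the introduction. For sufficiency, apply Corollary 6.1 to a pyramid and its base. ∎

Applying this to a pyramid over a polygon shows that every algebraic polygon is a 2-face of a projectively unique 4-polytope. By [BG], a polygon with five or more vertices has no 3-dimensional stamp. So for $k\ge2$, the least dimension in Question 1.1(1) is $\max\{k+1,4\}$.

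**Corollary 6.3.** *Let $d\ge2$. The projectively unique $d$-polytopes are dense in the space of convex bodies in $\mathbb R^d$ if and only if $d\ge4$.*

*Proof.* For $d\ge4$, approximate the body by a rational polytope and apply Corollary 6.1. For $d\le3$, projectively unique polytopes have boundedly many vertices, so they cannot approximate a ball. ∎

We have made no attempt to keep the number of vertices small, and we end with a quantitative problem.

**Question 6.4.** Fix $d\ge4$. Can the unit ball be approximated within $\varepsilon$ by a projectively unique $d$-polytope with $O(\varepsilon^{-(d-1)/2})$ vertices, as it can by arbitrary polytopes?
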